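\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prp}[thm]{Proposition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ntn}[thm]{Notation}
\newtheorem{exa}[thm]{Example}

\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\zt}{\zeta}
\newcommand{\et}{\eta}
\newcommand{\io}{\iota}
\newcommand{\te}{\theta}
\newcommand{\ld}{\lambda}
\newcommand{\sm}{\sigma}
\newcommand{\kp}{\kappa}
\newcommand{\ph}{\varphi}
\newcommand{\om}{\omega}
\newcommand{\Sm}{\Sigma}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{Z}_{>0}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Cub}{\operatorname{Cu}_{\mathrm{b}}}
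\newcommand{\QT}{\operatorname{QT}}
\newcommand{\T}{\operatorname{T}}
\newcommand{\her}{\operatorname{her}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Cr}{C^*_{\mathrm{r}}}
\newcommand{\cc}[1]{\langle #1 \rangle}
\newcommand{\wh}{\widehat}

\title{Pureness of Simple Crossed Products by Exact Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a simple reduced crossed product of a unital pure C*-algebra by an exact discrete group is pure, provided that the invariant quasitraces on the coefficient algebra are traces. No Rokhlin type condition, freeness, amenability, or restriction on the trace simplex is needed. The crossed product is either purely infinite, or has strict comparison by traces and stable rank one. The result covers all outer actions of exact groups on simple unital exact pure C*-algebras. It also covers their actions on $C(X,D)$, for $D$ of the same kind, which lie over minimal topologically free actions on~$X$. For amenable groups acting with the uniform Rokhlin property, in particular for~$\Z^d$, we remove the assumption on quasitraces. This extends a theorem of Archey, Buck, Mohammadkarimi, Phillips, and Seth for the group~$\Z$.
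\end{abstract}

\maketitle

\section{Introduction}

The crossed product of $C(X)$ by a minimal homeomorphism of an infinite compact metric space is $\cZ$-stable when the mean dimension is zero \cite{EN}, and can fail to have strict comparison otherwise \cite{GK}. One expects this obstruction to disappear if the coefficient algebra is already regular. Without nuclearity, a natural form of regularity is Winter's pureness \cite{Win}, which asks that the Cuntz semigroup be almost unperforated and almost divisible. All $\cZ$-stable algebras are pure \cite{Ror}. So are the algebras $\Cr(F_n)$ for $n \geq 2$ (\cite{AGKP}, \cite{APTV}), although they are not $\cZ$-stable.

Seth and Vilalta \cite{SV} showed that $C(X,D)$ is pure whenever $X$ is a compact metric space and $D$ is simple and pure. Archey, Buck, Mohammadkarimi, Phillips, and Seth then proved, for unital~$D$, that $C^*(\Z, C(X,D), \af)$ is pure if $\af$ lies over a minimal homeomorphism (Theorem~4.6 of \cite{ABMPS}). Their argument uses orbit breaking subalgebras, and is tied to the group~$\Z$. They also treat actions of compact groups which satisfy Rokhlin type conditions.

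Other groups have been approached in three ways. For amenable groups, Elliott, Li, Niu, and Wang \cite{ELNW} obtain strict comparison and stable rank one from a weak Rokhlin property and further comparison hypotheses. For algebras over~$X$, they derive this property from Niu's uniform Rokhlin property \cite{Niu1}, which to our knowledge has not been established for all free minimal actions. For simple nuclear coefficient algebras one can use equivariant $\cZ$-stability (\cite{OAI1}, \cite{Gar}). Finally, selflessness gives strict comparison for various simple crossed products with a unique trace, under conditions on the group or on the action. See \cite{GJKPR}, \cite{Ohs}, and \cite{Bell1}, and also \cite{Rob}, \cite{GR}, and \cite{Bell2} for related work.

Our main result, Theorem~\ref{T_Main}, needs none of these hypotheses. \emph{Let $\af$ be an action of an exact discrete group $G$ on a unital pure C*-algebra~$A$, and assume that every invariant quasitrace on $A$ is a trace. If $\Cr(G,A,\af)$ is simple, then it is pure.} The assumption on quasitraces is automatic when $A$ is exact \cite{Haa}. Exact groups include all amenable, linear, and hyperbolic groups. The action need not be outer, and the trace simplex is arbitrary.

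In particular, if $D$ is simple, unital, and pure, and its quasitraces are traces, then $\Cr(G, C(X,D), \af)$ is pure whenever $G$ is exact and $\af$ lies over a minimal topologically free action on~$X$. When $G$ is amenable and the action is free and minimal and has the uniform Rokhlin property, we prove this with no assumption on quasitraces. Both statements are in Theorem~\ref{T_CXD}. The second applies to all free minimal actions of~$\Z^d$, and so contains Theorem~4.6 of \cite{ABMPS} (whose proof takes $X$ to be infinite). We do not know whether exactness of~$G$, or the assumption on quasitraces, can be dropped from the main theorem.

The proof of the main theorem uses no towers. Its core is a restricted invertibility theorem (Theorem~\ref{T_RI}). Suppose $c$ is a positive contraction in the crossed product, and $\sm(1-c) \leq t$ for every state $\sm$ which has $A$ in its centralizer. Then $c$ can be made invertible by adding a positive element of $A$ whose rank is not much more than~$t$. We build this element from many pieces of very small rank, while controlling a resolvent. This is an adaptation of the barrier method for matrices of Batson, Spielman, and Srivastava (\cite{BSS}, \cite{SS}). The pieces come from a Lyapunov type theorem, in the spirit of \cite{AA}, and from a version of Popa's local quantization \cite{Popa}. The barrier argument leaves an error of small trace, and exactness of $G$ is used only to remove it.

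Section~\ref{S_Prelim} fixes notation. In Section~\ref{S_Coeff} we compare elements of $A$ inside the crossed product, and settle the traceless case. Section~\ref{S_Sample} constructs the pieces, and Section~\ref{S_RI} proves restricted invertibility. The main theorem is proved in Section~\ref{S_Main}. Section~\ref{S_CXD} treats $C(X,D)$, and Section~\ref{S_Ex} contains examples.

\section{Preliminaries}\label{S_Prelim}

\subsection{The Cuntz Semigroup and Pureness}

Let $C$ be a unital C*-algebra. We write $\precsim$ for Cuntz subequivalence, $\cc{a}$ for the class of $a$ in $\Cu(C)$, $\ll$ for compact containment, and $\her(a)$ for the hereditary subalgebra generated by~$a$. We let $\Cub(C)$ be the set of elements of $\Cu(C)$ dominated by a multiple of~$\cc{1}$.

A functional is a map $\ld \colon \Cu(C) \to [0,\infty]$ which preserves zero, addition, order, and suprema of increasing sequences. We set $\wh{\xi}(\ld) = \ld(\xi)$. The functionals with $\ld(\cc{1}) = 1$ are called normalized. They are the dimension functions $d_\tau$ of the elements $\tau$ of the compact convex set $\QT(C)$ of normalized $2$-quasitraces (\cite{BH}, \cite{ERS}). The tracial state space is $\T(C)$. Traces are extended to matrices without normalization.

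The following facts are standard; see \cite{APT}.
\begin{itemize}
\item[(C1)] If $x$ is selfadjoint, $a, b \geq 0$, and $x \leq a + b$, then $x_+ \precsim a \oplus b$.
\item[(C2)] If $a \precsim b$ and $\ep > 0$, then $(a - \ep)_+ = x^* x$ for some $x$ with $x x^* \in \her(b)$. Also, $(y^* y - \ep)_+ \sim (y y^* - \ep)_+$ for all~$y$.
\item[(C3)] If $\zt' \ll \zt \leq \et$, there is $\et_1$ with $\zt' + \et_1 \leq \et \leq \zt + \et_1$.
\item[(C4)] If $\xi' \ll \xi$, there are $n$ and positive contractions $a, a' \in M_n(C)$ with $a a' = a'$, $\xi' \leq \cc{(a' - \frac12)_+}$, and $\cc{a} \leq \xi$. In particular, $d_\tau(\xi') \leq \tau(a) \leq d_\tau(\xi)$ for $\tau \in \T(C)$.
\end{itemize}

\begin{dfn}
The algebra $C$ is \emph{pure} if, for all $k \in \N$, the relation $(k+1)\xi \leq k\et$ implies $\xi \leq \et$, and whenever $\xi' \ll \xi$ there is $\nu$ with $k\nu \leq \xi$ and $\xi' \leq (k+1)\nu$.
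\end{dfn}

\begin{lem}\label{L_Pure}
Let $C$ be pure, and let $\xi, \et \in \Cu(C)$.
\begin{enumerate}
\item\label{P1} If $\wh{\xi} \leq \gm \wh{\et}$ for some $\gm \in (0,1)$, then $\xi \leq \et$.
\item\label{P2} For $k \in \N$ there is $\nu$ with $k\nu \leq \xi \leq (k+1)\nu$.
\item\label{P3} For $0 < s < t$ there is $\zt$ with $s\wh{\xi} \leq \wh{\zt} \leq t\wh{\xi}$.
\item\label{P4} $C$ has no nonzero finite dimensional representation.
\end{enumerate}
\end{lem}

\begin{proof}
For (\ref{P1}) and (\ref{P2}), see Paragraphs 3.4 and~4.2 of \cite{APTV}. For (\ref{P3}), choose $k, l \in \N$ with $s(k+1) \leq l \leq tk$, and take $\zt = l\nu$ with $\nu$ as in~(\ref{P2}). For (\ref{P4}), apply (\ref{P2}) to $\cc{1}$ with $k$ larger than the dimension.
\end{proof}

\subsection{Crossed Products and Central States}

\begin{ntn}\label{N_Main}
Throughout, $\af \colon G \to \Aut(A)$ is an action of a discrete group on a unital pure C*-algebra, and $B = \Cr(G,A,\af)$. The standard unitaries are~$u_g$, and $E \colon B \to A$ is the standard conditional expectation. A \emph{monomial} is an element $a u_g$ with $a \in A$, and $B_0$ is the linear span of the monomials. We let $\io \colon \Cu(A) \to \Cu(B)$ be induced by the inclusion, and we let $\Lambda$ be the set of $G$-invariant normalized functionals on $\Cu(A)$.

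Let $\Sm$ be the compact convex set of states $\sm$ on $B$ such that $\sm(ab) = \sm(ba)$ for all $a \in A$ and $b \in B$. For $x \in B$, set $|x|_\Sm = \sup_{\sm \in \Sm} |\sm(x)|$.
\end{ntn}

The set $\Sm$ contains $\T(B)$, and contains $\tau \circ E$ for all $\tau \in \T(A)$. Each $\sm \in \Sm$ restricts to a trace on~$A$, and satisfies $\sm(aw) \geq 0$ for $a \in A_+$ and $w \in B_+$.

We will often replace $A$ by $M_n(A)$, and so $B$ by $M_n(B)$. This preserves all of our hypotheses. The set $\Sm$ becomes $\{\tr_n \otimes \sm \colon \sm \in \Sm\}$, where $\tr_n$ is the normalized trace.

\begin{lem}\label{L_Sigma}
If $z$ is a monomial, then $|zx|_\Sm = |xz|_\Sm$ for all $x \in B$. If $z \in B_0$, there is a constant $C_z$ such that $|zwz^*|_\Sm \leq C_z |w|_\Sm$ for all $w \in B_+$.
\end{lem}

\begin{proof}
The map $\sm \mapsto \sm(u_g \,\cdot\, u_g^*)$ is a bijection of~$\Sm$. The first claim now follows from $\sm(a u_g x) = \sm(u_g (x a u_g) u_g^*)$. For the second, $z \mapsto \sm(zwz^*)^{1/2}$ is a seminorm, and for $z = a u_g$ we have $\sm(zwz^*) = \sm(a^* a\, u_g w u_g^*) \leq \|a\|^2 |w|_\Sm$.
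\end{proof}

\section{Comparison of Coefficients}\label{S_Coeff}

In this section $G$ is arbitrary. We show that invariant functionals govern the comparison in $B$ of elements of~$A$, and that if $B$ is simple then every nonzero positive element dominates one from~$A$. For simple~$A$, a statement like the first is in \cite{ELNW}.

\begin{prp}\label{P_Coeff}
Assume that $A$ has no nontrivial invariant ideals. Let $\xi, \et \in \Cub(A)$, with $\et \neq 0$. If $\ld(\xi) < \ld(\et)$ for all $\ld \in \Lambda$, then $\io(\xi) \leq \io(\et)$.
\end{prp}

\begin{proof}
For $\mu, \nu \in \Cub(A)$, write $\mu \preceq \nu$ if $\io(\mu') \leq \io(\nu')$ whenever $\mu', \nu' \in \Cu(A)$ and $0 < s < t$ satisfy $\wh{\mu'} \leq s\wh{\mu}$ and $t\wh{\nu} \leq \wh{\nu'}$. By Lemma~\ref{L_Pure}(\ref{P1}), $\mu \leq \nu$ implies $\mu \preceq \nu$. Likewise $\mu \preceq g\mu$ for $g \in G$, because $\io(g\mu') = \io(\mu')$.

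The relation is transitive. Indeed, let $\mu \preceq \nu \preceq \om$, $\wh{\mu'} \leq s\wh{\mu}$, and $t\wh{\om} \leq \wh{\om'}$. Choose $s < s_1 < t_1 < t$, and use Lemma~\ref{L_Pure}(\ref{P3}) to find $\nu'$ with $s_1\wh{\nu} \leq \wh{\nu'} \leq t_1\wh{\nu}$. Then $\io(\mu') \leq \io(\nu') \leq \io(\om')$.

It is also additive. Let $\mu_i \preceq \nu_i$ for $i = 1,2$, and let $\mu', \nu', s, t$ be as in the definition for $\mu_1 + \mu_2$ and $\nu_1 + \nu_2$. Choose $s < s_1 < s_2 < t_1 < t_2 < t$, and then $\mu_i'$ and $\nu_i'$ with $s_1\wh{\mu_i} \leq \wh{\mu_i'} \leq s_2\wh{\mu_i}$ and $t_1\wh{\nu_i} \leq \wh{\nu_i'} \leq t_2\wh{\nu_i}$. Then $\mu' \leq \mu_1' + \mu_2'$, $\io(\mu_i') \leq \io(\nu_i')$, and $\nu_1' + \nu_2' \leq \nu'$.

Let $\xi' \ll \xi$. A finite sum of translates of $\et$ dominates~$\cc{1}$, so $\xi' \preceq m\et$ and $\cc{1} \preceq m\et$ for some~$m$. Let $f \colon \Cub(A) \to [0,\infty]$ be additive and $\preceq$-preserving, with $f(\et) = 1$. Then $f$ is invariant and $0 < f(\cc{1}) < \infty$. The formula $\ld(\zt) = \sup_{\zt' \ll \zt} f(\zt') / f(\cc{1})$ defines an element of~$\Lambda$, and
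\[
f(\xi') \leq f(\cc{1})\ld(\xi) < f(\cc{1})\ld(\et) \leq f(\et).
\]
By the Goodearl--Handelman lemma (Proposition~2.1 of \cite{OPR}), domination by a multiple of $\et$ and strict inequality at all such $f$ imply that $(k+1)\xi' \preceq k\et$ for some $k \in \N$. Taking $s = 1/(k+1)$ and $t = 1/k$ gives $\io(\xi') \leq \io(\et)$. Now take the supremum over~$\xi'$.
\end{proof}

The next lemma is a relative of Kishimoto's lemma \cite{Kis} and Kirchberg's slice lemma. Simplicity of $B$ takes the place of outerness.

\begin{lem}\label{L_Slice}
Assume that $B$ is simple. For every nonzero $b \in B_+$ there is a nonzero $a \in A_+$ such that $a \precsim b$ in~$B$.
\end{lem}

\begin{proof}
Choose $c_1, \ldots, c_m \in B$ with $\sum_j c_j^* b c_j = 1$, and $z_{jk} \in B_0$ with $\sum_{j,k} \|z_{jk} - c_j^* b c_k\| < \frac18$. Let $\ph$ be a pure state of~$A$. Its support $p \in A^{**}$ is a minimal projection. By Lemma~\ref{L_Pure}(\ref{P4}) and Kadison transitivity, there are unitaries $w_1, w_2, \ldots \in A$ with $\ph(w_n^* w_l) = 0$ for $n \neq l$. Then $w_n p \to 0$ weak*.

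For a monomial $x = a u_g$, set $x(n,l) = p w_n^* a \af_g(w_l p)$. These elements form a bounded subset of $p A^{**} \af_g(p)$, which has dimension at most one. They tend to zero when one index is fixed and the other tends to infinity. Pass to a subsequence along which $x(n,n)$ converges for each of the finitely many monomials $x$ occurring in the~$z_{jk}$. We can then select $m$ of the unitaries, relabelled $w_1, \ldots, w_m$, for which the elements $x(j,j) - x(1,1)$, and $x(j,k)$ for $j \neq k$, are as small as we wish. So we can arrange that
\[
y = \sum_{j,k} w_j^* z_{jk} w_k - \sum_j w_1^* z_{jj} w_1 = \sum_g d_g u_g
\quad \text{satisfies} \quad
\sum_g \|p d_g \af_g(p)\| < \tfrac14.
\]
With $v = \sum_j c_j w_j$, we have $\|v^* b v - 1 - y\| < \frac14$.

Let $(e_i)$ be a decreasing net of positive contractions in $A$ with limit $p$ in~$A^{**}$. For $d \in A$, the number $\|e_i^{1/2} d \af_g(e_k)^{1/2}\|^2$ is decreasing in both indices. By compactness of the state space, its infimum over $i$ is
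\[
\|p d \af_g(e_k)^{1/2}\|^2 = \ph(d \af_g(e_k) d^*),
\]
and the infimum of this over $k$ is $\|p d \af_g(p)\|^2$. Hence $\|eye\| < \frac14$ for some $e = e_i^{1/2}$. Then $\|e v^* b v e - e^2\| < \frac12$ and $\|e\| = 1$. Take $a = (e^2 - \frac12)_+$.
\end{proof}

\begin{cor}\label{C_PI}
If $B$ is simple and $\Lambda = \varnothing$, then $B$ is purely infinite, and in particular pure.
\end{cor}

\begin{proof}
By Lemma~\ref{L_Slice} and Proposition~\ref{P_Coeff}, every nonzero element of $B_+$ dominates all multiples of~$\cc{1}$. So $\Cu(B) = \{0, \infty\}$.
\end{proof}

\section{Elements of Small Rank}\label{S_Sample}

We now construct the pieces used in the barrier argument. In this section and the next, we assume that $A$ has an invariant tracial state, so that $\T(B)$ and $\Sm$ are nonempty.

\subsection{A Lyapunov Type Theorem}

We show that a positive contraction can be weakly approximated by elements whose rank is close to its trace. Pureness enters through the following lemma.

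\begin{lem}\label{L_Osc}
Let $N \in \N$ and $\kp \in (0,1)$. There is $c \in (0,1)$ with the following property. For every positive contraction $q \in A$, every set $F$ of at most $N$ monomials, and every $\ep > 0$, there is a selfadjoint contraction $s \in A$ such that, for $z \in F$ and $\sm \in \Sm$,
\[
|\sm(sz)| < \ep
\qquad \text{and} \qquad
\sm(sqsq) \geq c(\sm(q) - \kp).
\]
\end{lem}

\begin{proof}
Set $\rho = \kp/4$ and $M = 2N+1$. Choose $k \geq 2$ with $3M(k+1)/k^2 \leq \rho$, and set $c = \rho^2/(2k+2)$. Let $q$, $F$, and $\ep$ be given. We may assume that $F$ consists of contractions. Set $F' = F \cup F^* \cup \{q\}$, and choose $L$ with $L^{-1/2} < \min(\ep, c\rho)$.

Choose $\nu$ with $k\nu \leq \cc{(q-\rho)_+} \leq (k+1)\nu$, and then $\nu' \ll \nu$ with $\cc{(q-2\rho)_+} \leq (k+1)\nu'$. By (C2) and functional calculus, there are positive contractions $e, e' \in \her((q-\rho)_+)$ such that $e'e = e$, $\cc{e'} \leq \nu$, and
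\[
\tau(e) \geq d_\tau(\nu') \geq \frac{\tau(q) - 2\rho}{k+1}
\qquad (\tau \in \T(A)).
\]
Define elements of $A_+$ by
\[
w = \sum_{z \in F'} z^* (e')^2 z
\qquad \text{and} \qquad
f = (q - \rho - Lw)_+.
\]
Each term of $w$ is Cuntz subequivalent in $A$ to a translate of~$e'$, and every normalized functional is at most $1/k$ on each translate of~$\nu$. So $\ld(\cc{w}) \leq M/k$ for all normalized~$\ld$. By (C1), $k\nu \leq \cc{f} + \cc{w}$. Hence $\ld(\nu) \leq \ld(\cc{f})/k + M/k^2$.

Choose $\zt$ with $2Mk^{-2}\wh{\cc{1}} \leq \wh{\zt} \leq 3Mk^{-2}\wh{\cc{1}}$. Then $\ld(\nu) \leq \frac12 \ld(\cc{f} + \zt)$ for normalized~$\ld$, and this is trivial if $\ld(\cc{1})$ is $0$ or~$\infty$. Thus $\cc{e'} \leq \cc{f} + \zt$. Write $\zt = \cc{b}$. Since $e'e = e$, (C2) gives $x$ with $x^* x = e$ and $x x^* \in \her(f \oplus b)$. The first component $v \in A$ of $x$ satisfies $v v^* \in \her(f)$, $v^* v \leq e$, and
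\[
\tau(v^* v) \geq \tau(e) - d_\tau(\zt) \geq \frac{\tau(q) - 3\rho}{k+1}
\qquad (\tau \in \T(A)).
\]

Let $P \in A^{**}$ be the support projection of~$f$. Then $v = Pv = ve'$ and $P(q - \rho - Lw)P \geq 0$. Therefore $v^* q v \geq \rho v^* v$ and $v^* w v \leq 1/L$. The latter gives $\|e' z v\| \leq L^{-1/2}$ for $z \in F'$.

Set $s = \frac12(v + v^*)$. For $\sm \in \Sm$ and $z \in F'$ we have $\sm(vz) = \sm(e'zv)$, and $\sm(v^* z)$ is the conjugate of $\sm(vz^*)$. So $|\sm(sz)| \leq L^{-1/2} < \ep$. Next, $|\sm(vqvq)| = |\sm(v\, e'qv\, q)| \leq L^{-1/2}$. Since $v^* v \in \her((q-\rho)_+)$, we also have $\sm(v^* q v q) \geq \rho\, \sm(v^* v q) \geq \rho^2 \sm(v^* v)$. Thus
\[
\sm(sqsq) \geq \tfrac12 \rho^2 \sm(v^* v) - \tfrac12 L^{-1/2} \geq c(\sm(q) - 4\rho). \qedhere
\]
\end{proof}

\begin{prp}\label{P_Sample}
Let $(C, \Omega)$ be either $(A, \Sm)$ or $(B, \T(B))$. Let $a \in C$ be a positive contraction, let $F \subseteq B$ be finite, and let $\ep > 0$. Then there is a positive contraction $e \in \overline{aCa}$ such that, for all $\sm \in \Omega$ and $z, z' \in F$,
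\[
d_\sm(e) \leq \sm(a) + \ep
\qquad \text{and} \qquad
|\sm(z(e-a)z')| \leq \ep.
\]
\end{prp}

We call $e$ a \emph{sample} of~$a$.

\begin{proof}
First take $(C, \Omega) = (A, \Sm)$. By approximation and Lemma~\ref{L_Sigma}, it suffices to control $|(e-a)z|_\Sm$ for $z$ in a finite set $F$ of contractive monomials with $1 \in F$. Fix a small $\kp > 0$, and let $c$ be given by Lemma~\ref{L_Osc} for $N = |F| + 1$. Choose $n$ with $(1-c)^n \leq \kp/2$, and set $\te = \kp/(6n)$.

Starting with $a_0 = a$, define
\[
q_j = a_j - a_j^2, \qquad x_j = q_j^{1/2} s_j q_j^{1/2}, \qquad a_{j+1} = a_j + x_j.
\]
Here $s_j$ is given by Lemma~\ref{L_Osc} for~$q_j$, tolerance~$\te$, and the monomials $q_j^{1/2} z q_j^{1/2}$ with $z \in F \cup \{a_j\}$. Since $-q_j \leq x_j \leq q_j$, each $a_j$ is a positive contraction in $\overline{aCa}$. We have $|\sm(x_j z)| < \te$ for $z \in F \cup \{a_j\}$, and $\sm(x_j^2) = \sm(s_j q_j s_j q_j)$. Hence
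\begin{align*}
\sm(q_{j+1}) - \kp
&= \sm(q_j) - \kp + \sm(x_j) - 2\sm(x_j a_j) - \sm(x_j^2) \\
&\leq (1-c)(\sm(q_j) - \kp) + 3\te.
\end{align*}
It follows that $\sm(q_n) \leq 2\kp$, and that $|\sm((a_n - a)z)| \leq \kp$ for $z \in F$.

Set $e = (2a_n - 1)_+$. For $t \in [0,1]$ we have
\begin{equation}\label{Eq_Cut}
|(2t-1)_+ - t| \leq 2t(1-t)
\qquad \text{and} \qquad
\chi_{(1/2, 1]}(t) \leq t + 2t(1-t).
\end{equation}
So $d_\sm(e) \leq \sm(a) + 5\kp$, and $|\sm((e - a_n)z)| \leq 2\kp^{1/2}$ by the Cauchy--Schwarz inequality. For small $\kp$ this proves the first case.

The same iteration proves the second case, once we have Lemma~\ref{L_Osc} for $q \in B$, finite $F \subseteq B$, and $\T(B)$ in place of~$\Sm$. To get it, set $\dt = \kp^2/2$. Let $e_0 \in A$ be a sample of $\dt \cdot 1$, tested against $F \cup \{1, q, q^2\}$, and set $s = e_0 - \dt$. Then $\tau(sz)$ is small for $z \in F$. The Cauchy--Schwarz inequality gives $\tau(e_0 q)^2 \leq d_\tau(e_0)\, \tau(e_0 q e_0 q)$. So, up to an error which can be made uniformly small,
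\[
\tau(sqsq) = \tau(e_0 q e_0 q) - 2\dt\tau(e_0 q^2) + \dt^2\tau(q^2)
\]
is at least $\dt\tau(q)^2 - \dt^2$. Taking the error below $\dt^2$, we get $\tau(sqsq) \geq \dt(\tau(q)^2 - \kp^2) \geq \kp^3(\tau(q) - \kp)$.
\end{proof}

\subsection{A Second Moment Estimate}

Let $\mathcal{L} \subseteq B$ be the real linear span of the elements $y - uyu^*$, for $y \in B$ selfadjoint and $u \in A$ unitary. The states which vanish on $\mathcal{L}$ are exactly those in~$\Sm$.

The next lemma is a form of Popa's local quantization principle (Appendix A.1 of \cite{Popa}). We give a proof because $\sm$ need not be a trace.

\begin{lem}\label{L_Quant}
Let $\sm \in \Sm$, $x \in \mathcal{L}$, and $\ep > 0$. Then there are projections $p_1, \ldots, p_n \in \pi_\sm(A)''$ with sum $1$ such that $\sum_k \sm(p_k x p_k x p_k) < \ep$. Here we suppress $\pi_\sm$, and extend $\sm$ normally to $\pi_\sm(B)''$.
\end{lem}

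\begin{proof}
Let $H$ be the GNS space, with cyclic vector~$\xi_\sm$, and set $Q = \pi_\sm(A)''$. The vectors $u_g\xi_\sm$ define a separating family of normal traces on~$Q$. By Lemma~\ref{L_Pure}(\ref{P4}), $Q$ is of type $\mathrm{II}_1$. Since $Q$ centralizes~$\sm$, the space $H$ is a $Q$-bimodule, and $V(u)\zt = u\zt u^*$ is a unitary representation of the unitary group of~$Q$. The vector $\xi = x\xi_\sm$ is orthogonal to the $Q$-central vectors. We must make $\|\sum_k p_k \xi p_k\|^2$ less than~$\ep$.

For a unital matrix subalgebra $F \subseteq Q$, let $P_F$ be the projection onto the $F$-central vectors. We claim that there is a unital $F_1 \cong M_2$ in $Q_1 = F' \cap Q$ with
\begin{equation}\label{Eq_Decay}
\|P_{F \vee F_1}\xi\|^2 \leq \tfrac78 \|P_F\xi\|^2.
\end{equation}
We may assume $\zt = P_F\xi$ is nonzero. The element of least norm in the closed convex hull of the orbit of $\zt$ under the unitaries of $Q_1$ is central for both $F$ and~$Q_1$. It is also orthogonal to the $Q$-central vectors, so it is zero. Hence there is a unitary $u \in Q_1$, which we may take to have finite spectrum, with $\operatorname{Re}\langle V(u)\zt, \zt\rangle < \frac12\|\zt\|^2$. Let $r_1, \ldots, r_l$ be its spectral projections, and let $\Pi$ be the projection $\et \mapsto \sum_i r_i \et r_i$. As $\Pi V(u) = \Pi$, we get $\|\Pi\zt\|^2 \leq \|\frac12(\zt + V(u)\zt)\|^2 \leq \frac34\|\zt\|^2$.

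Choose symmetries $t_i \in r_i Q_1 r_i$ whose two spectral projections are equivalent. The average of $V(\sum_i \pm t_i)\zt$ over all choices of signs is $\sum_i t_i \zt t_i$. This vector is in the range of~$\Pi$, and has norm $\|\Pi\zt\|$. So some $t = \sum_i \pm t_i$ satisfies $\langle V(t)\zt, \zt\rangle \leq \frac34\|\zt\|^2$. This $t$ lies in a unital $F_1 \cong M_2$ in~$Q_1$, and $\|P_{F_1}\zt\|^2 \leq \|\frac12(\zt + V(t)\zt)\|^2 \leq \frac78\|\zt\|^2$. This proves~(\ref{Eq_Decay}).

Iterating, we find $F \cong M_n$ with $\|P_F\xi\|^2 + \|\xi\|^2/(n+1) < \ep$. As an $F$-bimodule, $H$ is a multiple of $L^2(M_n)$. Let $\Pi_0$ be the projection $\et \mapsto \sum_k e_{kk} \et e_{kk}$. By Schur's lemma, the average of $V(w)\Pi_0 V(w)^*$ over the unitary group of $F$ is $P_F + (1 - P_F)/(n+1)$. So $p_k = w e_{kk} w^*$ works for some~$w$.
\end{proof}

\begin{prp}\label{P_Second}
Let $R \in B_0$ be positive, let $\Phi > |R|_\Sm$, let $\dt \in (0,1]$, and let $\ep > 0$. Then there is $e \in A_+$ such that, for all $\sm \in \Sm$:
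\begin{enumerate}
\item\label{S1} $d_\sm(e) \leq \dt + \ep$.
\item\label{S2} $|\sm(ReR) - \dt\sm(R^2)| \leq \ep$.
\item\label{S3} $\sm(ReReR) \leq \Phi\sm(ReR) + \dt^2\|R\|^3 + \ep$.
\end{enumerate}
\end{prp}

\begin{proof}
Choose $\mu > 0$ with $|R|_\Sm < \Phi - \mu$. There is $x \in \mathcal{L}$ with $R - x \leq \Phi - \mu$. Otherwise, separating $\Phi - \mu - R + \mathcal{L}$ from the open cone of positive invertible elements would give $\sm \in \Sm$ with $\sm(R) \geq \Phi - \mu$. Let $C_R$ be as in Lemma~\ref{L_Sigma}, and choose $\te > 0$ with $\te(1 + 2C_R/\mu) \leq \ep$.

Consider finite families of pairs $(r_k, q_k)$ of positive contractions in $A$ with $\sum_k r_k = 1$ and $q_k r_k = r_k$. Associate to such a family the continuous affine function $\Theta(\sm) = \sum_k \sm(r_k (q_k x q_k)^2)$ on~$\Sm$. These functions form a convex set, since we can concatenate families and rescale the~$r_k$.

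For fixed~$\sm$, the infimum of $\Theta(\sm)$ is zero. To see this, take $p_1, \ldots, p_n$ from Lemma~\ref{L_Quant}, and approximate $\sum_k k p_k$ strongly by a bounded net of selfadjoint elements $s \in A$. Use $r_k = f_k(s)$ and $q_k = f_k'(s)$, where $f_k, f_k' \colon \mathbb{R} \to [0,1]$ are continuous, $\sum_k f_k = 1$, $f_k' f_k = f_k$, and $f_k(l) = f_k'(l) = \dt_{kl}$ for $l = 1, \ldots, n$. Then $\Theta(\sm) \to \sum_k \sm(p_k x p_k x p_k)$. By the minimax theorem, there is now a single family with $\Theta < \te$ on all of~$\Sm$. Fix it, and set $x_k = q_k x q_k$.

Use Proposition~\ref{P_Sample} to choose, one after another, samples $e_k \in \her(r_k)$ of~$\dt r_k$. Test $e_k$ against $1$, $R$, $x_k^2$, all $R r_l R$, and the elements $R e_l R$ with $l < k$. Set $e = \sum_k e_k$. With small enough tolerances, (\ref{S1}) and (\ref{S2}) hold, $\sum_k \sm(e_k x_k^2) \leq 2\te$, and
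\[
\sum_{k \neq l} \sm(R e_k R e_l R)
\leq \dt^2 \sum_{k \neq l} \sm(R r_k R r_l R) + \te
\leq \dt^2 \sm(R^3) + \te.
\]
For the first inequality, in each term replace the later sample by $\dt r_k$ and then the earlier one by~$\dt r_l$. The second holds because $\sum_k r_k = 1$ and the omitted terms are positive.

It remains to estimate the terms with $k = l$. We have $e_k q_k = e_k$ and $x_k \leq \mu + x_k^2/\mu$. Therefore
\[
e_k R e_k \leq (\Phi - \mu) e_k^2 + e_k x_k e_k \leq \Phi e_k + \mu^{-1} e_k x_k^2 e_k.
\]
The element $w = \sum_k e_k x_k^2 e_k$ satisfies $\sm(w) \leq \sum_k \sm(e_k x_k^2) \leq 2\te$ for all $\sm \in \Sm$. So $\sum_k \sm(R e_k R e_k R) \leq \Phi\sm(ReR) + 2C_R\te/\mu$, and (\ref{S3}) follows.
\end{proof}

\section{Restricted Invertibility in Crossed Products}\label{S_RI}

We run the barrier argument of \cite{BSS} and \cite{SS}, with all the states in $\Sm$ at once in place of the matrix trace. The first lemma is a single step.

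\begin{lem}\label{L_Step}
Let $M \in B_+$ be invertible, set $R = M^{-1}$, let $\Phi > |R|_\Sm$, and let $0 < \dt \leq 1/\Phi$. Then there is $k \in A_+$ such that, for all $\sm \in \Sm$, we have $d_\sm(k) \leq \dt\Phi + \dt^2$ and
\[
\sm((M+k)^{-1}) \leq \sm(R) - \dt\sm(R^2) + \dt^2(\|R\|^3 + 1).
\]
\end{lem}

\begin{proof}
We can approximate $R$ in norm by elements $R' \in B_0$ with $R' \geq R$, and then $(M+k)^{-1} \leq ((R')^{-1} + k)^{-1}$. So it suffices to treat $R \in B_0$, with $\frac12$ in place of the final~$1$.

Apply Proposition~\ref{P_Second} with $\dt\Phi$ in place of $\dt$ and a small~$\ep$, getting~$e$. For $t > 0$, set $Y = t^{-1} + e^{1/2} R e^{1/2}$. The Woodbury identity and the inequality $Y^{-1} \geq 2\Phi^{-1} - \Phi^{-2} Y$ give
\begin{align*}
(M + te)^{-1} &= R - R e^{1/2} Y^{-1} e^{1/2} R \\
&\leq R - (2\Phi^{-1} - t^{-1}\Phi^{-2}) ReR + \Phi^{-2} ReReR.
\end{align*}
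Hence
\[
\sm((M + te)^{-1}) \leq \sm(R) - (\Phi^{-1} - t^{-1}\Phi^{-2})\sm(ReR) + \dt^2\|R\|^3 + \Phi^{-2}\ep.
\]
Since $\sm(ReR)$ is within $\ep$ of $\dt\Phi\sm(R^2)$, we can take $k = te$ with $t$ large.
\end{proof}

In the next proposition, it is essential that the lower bound $\bt^2$ does not depend on~$\rho$.

\begin{prp}\label{P_Barrier}
Let $c \in B$ be a positive contraction, and let $t \in [0,1]$ satisfy $|1-c|_\Sm \leq t$. Let $\bt \in (0,1)$ and $\rho > 0$. Then there are $h \in A_+$ and $y \in B_+$ such that
\[
c + h + y \geq \bt^2, \qquad |y|_\Sm \leq \rho, \qquad \text{and} \qquad d_\sm(h) \leq t + 6\bt \quad (\sm \in \Sm).
\]
\end{prp}

\begin{proof}
Set $\Phi = t/\bt + 2$ and $\ell = \bt + \bt^2$. Choose $\gm \in (0, \bt]$ with $2\gm\ell\Phi \leq \rho$, and set $K = \gm^{-3} + 1$. Choose $n$ so large that $\dt = \ell/n$ satisfies $\dt \leq \min(\gm, 1/\Phi)$ and $\ell\dt K + \dt\gm^{-2} < 1$. We construct $M_0, \ldots, M_n \in B$ with
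\begin{equation}\label{Eq_Ind}
M_j \geq \gm
\qquad \text{and} \qquad
|M_j^{-1}|_\Sm \leq \Phi - 1 + j\dt^2 K.
\end{equation}
Take $M_0 = c + \bt$. Convexity gives $M_0^{-1} \leq (1-c)/\bt + 1$, so (\ref{Eq_Ind}) holds for $j = 0$.

Given $M_j$, set
\[
y_j = (\gm + \dt - M_j)_+
\qquad \text{and} \qquad
M_j' = M_j - \dt + y_j.
\]
By functional calculus, $\gm \leq M_j' \leq M_j$,
\[
y_j \leq 2\gm\dt M_j^{-1},
\qquad \text{and} \qquad
(M_j')^{-1} \leq M_j^{-1} + \dt (M_j')^{-2}.
\]
In particular, $|(M_j')^{-1}|_\Sm < \Phi$. Apply Lemma~\ref{L_Step} to~$M_j'$, getting $k_j \in A_+$, and set $M_{j+1} = M_j' + k_j$. For $\sm \in \Sm$,
\[
\sm(M_{j+1}^{-1}) \leq \sm\bigl((M_j')^{-1} - \dt (M_j')^{-2}\bigr) + \dt^2 K \leq \sm(M_j^{-1}) + \dt^2 K.
\]
This completes the induction.

Set $h = \sum_{j<n} k_j$ and $y = \sum_{j<n} y_j$. Then $c + h + y - \bt^2 = M_n \geq 0$ and $|y|_\Sm \leq 2\gm\ell\Phi \leq \rho$. Finally,
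\[
d_\sm(h) \leq \ell\Phi + \ell\dt \leq (1+\bt)(t + 2\bt) + \bt \leq t + 6\bt. \qedhere
\]
\end{proof}

Recall that $G$ is exact if $\Cr(G, -)$ preserves short exact sequences \cite{KW}.

\begin{thm}\label{T_RI}
Let $G$ be exact. Let $c \in B$ be a positive contraction, let $t \in [0,1]$ satisfy $|1-c|_\Sm \leq t$, and let $\ep > 0$. Then there is $h \in A_+$ such that $c + h$ is invertible and $d_\tau(h) \leq t + \ep$ for every invariant $\tau \in \T(A)$.
\end{thm}

\begin{proof}
Fix $\bt \in (0,1)$ with $7\bt \leq \ep$. Apply Proposition~\ref{P_Barrier} with $\rho = 1/n$, getting $h_n$ and~$y_n$. Set $r_n = (\bt^2 - c - h_n)_+$. For invariant $\tau \in \T(A)$, the state $\tau \circ E$ is a trace, and $\bt^2 - c - h_n \leq y_n$. So $\tau(E(r_n)) \leq 1/n$.

Let $\widetilde{A} = \ell^\infty(\N, A)$ with the coordinatewise action, and let $\widetilde{B} = \Cr(G, \widetilde{A})$. It contains~$B$, and there are coordinate homomorphisms $\pi_n \colon \widetilde{B} \to B$. Although $(h_n)$ may be unbounded, $s = ((1 + h_n)^{-1})_n$ is in~$\widetilde{A}$. The positive contraction
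\[
z = s^{1/2}(1 + s^{1/2} c s^{1/2})^{-1} s^{1/2} \in \widetilde{B}
\]
satisfies $\pi_n(z) = (1 + h_n + c)^{-1}$. Applying the function $\mu \mapsto (\bt^2 + 1 - \mu^{-1})_+$, with value $0$ at~$0$, we get a positive contraction $r \in \widetilde{B}$ with $\pi_n(r) = r_n$.

Let $J \subseteq \widetilde{A}$ be the invariant ideal of sequences $(a_n)$ such that $\tau(a_n^* a_n) \to 0$ uniformly over invariant $\tau \in \T(A)$. The conditional expectation of $r$ is $(E(r_n))_n$, which is in~$J$. The conditional expectation on $\Cr(G, \widetilde{A}/J)$ is faithful, so $r$ has image zero in this algebra. By exactness, $r \in \Cr(G, J)$.

Hence there is a positive contraction $e = (e_n) \in J$ with $\|r - ere\| < \bt^2/4$. Set $k_n = (e_n^2 - \bt^2/4)_+ \in A_+$. Then $r_n \leq k_n + \bt^2/2$. Since $c + h_n + r_n \geq \bt^2$, we get $c + h_n + k_n \geq \bt^2/2$. Moreover, $d_\tau(k_n) \leq 4\bt^{-2}\tau(e_n^2) \to 0$ uniformly over invariant~$\tau$. Take $h = h_n + k_n$ with $n$ large.
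\end{proof}

\section{Pureness of Crossed Products by Exact Groups}\label{S_Main}

We first compare elements whose ranks are separated by a constant. We then reach the general case by cutting an element into small parts. The following averaging lemma is known, and its method goes back to Haagerup and Zsid\'o \cite{HZ}.

\begin{lem}\label{L_Av}
Let $C$ be a simple unital C*-algebra with $\T(C) \neq \varnothing$. Let $b \in C$ be selfadjoint, with $\tau(b) < t$ for all $\tau \in \T(C)$. Then there are unitaries $w_1, \ldots, w_m \in C$ with $\frac1m \sum_j w_j^* b w_j \leq t$.
\end{lem}

\begin{proof}
Choose $\max_\tau \tau(b) < t_1 < t_2 < t$. By the minimax theorem, it suffices to find for each state an average on which that state is less than $(t_2 + t)/2$. By Kaplansky density, it therefore suffices to find an average in $C^{**}$ which is at most~$t_2$. On the finite summand, Dixmier's theorem gives averages close to the center valued trace of~$b$, which is less than~$t_1$.

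On the properly infinite summand, let $p$ be the support of $(t_1 - b)_+$. This element is full in~$C$, so finitely many copies of $p$ dominate~$1$. Thus $p$ is properly infinite and $p \sim 1$. Choose $p' \leq p$ with $p' \sim p - p' \sim 1$. For $m \geq 2$, write $1 = q_1 + \cdots + q_m$ with $q_j \sim 1$, and choose unitaries with $w_j^*(1 - p')w_j = q_j$. Since $b \leq t_1 + \|b - t_1\|(1 - p')$, the average is at most $t_1 + \|b - t_1\|/m$.
\end{proof}

\begin{prp}\label{P_Unif}
Assume that $G$ is exact, that $B$ is simple, and that $\Lambda$ is nonempty and consists of dimension functions of traces. Let $\xi, \et \in \Cu(B)$ satisfy
\[
\sup_{\tau \in \T(B)} d_\tau(\xi) < \inf_{\tau \in \T(B)} d_\tau(\et).
\]
Then $\xi \leq \et$.
\end{prp}

\begin{proof}
Let $\xi' \ll \xi$, and choose $t_1 < t_2$ strictly between the two sides. By (C4) and compactness of $\T(B)$, there are positive contractions $a, a', b \in M_n(B)$ such that $aa' = a'$, $\xi' \leq \cc{a'}$, $\cc{b} \leq \et$, and $\tau(a) < t_1 < t_2 < \tau(b)$ for all $\tau \in \T(B)$. Replacing $A$ by $M_n(A)$ and rescaling, we may assume $n = 1$. Set $\ep = (t_2 - t_1)/3$.

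Choose unitaries with $\frac1m \sum_j w_j^* a w_j \leq t_1$, and let $W$ be the row $m^{-1/2}(w_1, \ldots, w_m)$. As $WW^* = 1$, the map $\psi(x) = W^* x W$ is a homomorphism $B \to M_m(B)$ which preserves Cuntz classes. For $\sm \in \Sm$ we have $(\tr_m \otimes \sm)(\psi(a)) \leq t_1/m$. Apply Theorem~\ref{T_RI} to $M_m(A)$ and $c = 1 - \psi(a)$. We get $h \in M_m(A)_+$ such that $c + h$ is invertible and $d_\tau(h) \leq t_1 + \ep$ for all invariant $\tau \in \T(A)$. Since $\psi(a')(c + h)\psi(a') = \psi(a') h \psi(a')$, we have $a' \precsim h$.

In the same way, Lemma~\ref{L_Av} for $-b$ gives $l \in \N$ and a positive contraction $c' \in M_l(B)$ with $c' \sim b$ and $(\tr_l \otimes \sm)(1 - c') \leq 1 - t_2/l$ for $\sm \in \Sm$. Theorem~\ref{T_RI} gives $h' \in M_l(A)_+$ and $\mu > 0$ such that $c' + h' \geq 2\mu$ and $d_\tau(h') \leq l - t_2 + \ep$ for invariant~$\tau$. Set $q = (\mu - h')_+ \in M_l(A)_+$. Then $q c' q \geq \mu q^2$, so $q \precsim b$. Also $d_\tau(q) \geq l - d_\tau(h') \geq t_2 - \ep$.

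Thus $\ld(\cc{h}) < \ld(\cc{q})$ for all $\ld \in \Lambda$. Proposition~\ref{P_Coeff} gives $h \precsim q$ over~$B$. Hence $\xi' \leq \et$, and the result follows.
\end{proof}

\begin{lem}\label{L_Split}
Assume that $\T(B) \neq \varnothing$. Let $a, a' \in M_m(B)$ be positive contractions with $aa' = a'$, and let $\te > 0$. Then there are $\zt_0, \ldots, \zt_k \in \Cu(B)$ such that $\cc{(a' - \frac12)_+} \leq \sum_j \zt_j$ and, for all $\tau \in \T(B)$,
\[
d_\tau(\zt_j) \leq \te \quad (0 \leq j \leq k)
\qquad \text{and} \qquad
\sum_j d_\tau(\zt_j) \leq \tau(a) + \te.
\]
\end{lem}

\begin{proof}
We may assume $m = 1$. Let $\mathcal{M}$ be the quotient of $\ell^\infty(\N, B)$ by the ideal of sequences with $\sup_{\tau \in \T(B)} \tau(x_n^* x_n) \to 0$. The limit traces $(x_n) \mapsto \lim_{n \to \om} \tau_n(x_n)$, for $\tau_n \in \T(B)$ and free ultrafilters~$\om$, form a separating family on~$\mathcal{M}$.

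Let $b \in \mathcal{M}$ be a positive contraction and let $z \in \mathcal{M}$. Apply Proposition~\ref{P_Sample} for $(B, \T(B))$ termwise, and use $\tau(e - e^2) \leq d_\tau(e) - \tau(e)$. We get a projection $p \in \mathcal{M}$ with $\tau(p) = \tau(b)$ and $\tau(pz) = \tau(bz)$ for all limit traces~$\tau$.

Taking $b = a$ and $z = a'$ gives a projection $p \geq a'$ with $\tau(p) = \tau(a)$. If $q$ is a projection, taking $b = q/j$ and $z = 1 - q$ gives a subprojection of $q$ of trace $\tau(q)/j$. Fix $k > 1/\te$. By induction, $p = p_1 + \cdots + p_k$ for projections with $\tau(p_j) = \tau(a)/k$.

Lift $p_j$ to a sequence $(x_{j,n})_n$ of positive contractions, and set $e_{j,n} = (2x_{j,n} - 1)_+$. This sequence also lifts~$p_j$. By (\ref{Eq_Cut}), $d_\tau(e_{j,n}) \leq \tau(a)/k + o(1)$ uniformly on $\T(B)$. The elements $r_n = (a' - \sum_j e_{j,n})_+$ represent $0$ in~$\mathcal{M}$, so $d_\tau((r_n - \frac12)_+) \to 0$ uniformly. Finally, $a' - \frac12 \leq \sum_j e_{j,n} + (r_n - \frac12)_+$. By (C1), for large $n$ we can take $\zt_0 = \cc{(r_n - \frac12)_+}$ and $\zt_j = \cc{e_{j,n}}$.
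\end{proof}

The next proof embeds the parts one at a time, an idea familiar from the dimension reduction arguments of \cite{APRT} and \cite{APTV}.

\begin{thm}\label{T_Main}
Let $\af$ be an action of an exact discrete group $G$ on a unital pure C*-algebra~$A$. Assume that every invariant normalized $2$-quasitrace on $A$ is a trace, and that $B = \Cr(G,A,\af)$ is simple. Then $B$ is pure. More precisely:
\begin{enumerate}
\item\label{M1} If $A$ has no invariant tracial state, then $B$ is purely infinite.
\item\label{M2} Otherwise, $B$ is stably finite and has strict comparison by traces: if $\xi, \et \in \Cu(B)$ and $d_\tau(\xi) < d_\tau(\et)$ for all $\tau \in \T(B)$, then $\xi \leq \et$.
\end{enumerate}
\end{thm}

\begin{proof}
Case (\ref{M1}) is Corollary~\ref{C_PI}. In case (\ref{M2}), $\T(B)$ is nonempty and its elements are faithful, so $B$ is stably finite.

Let $\xi$ and $\et$ be as in~(\ref{M2}), and let $\xi' \ll \xi'' \ll \xi$. Choose $a$ and $a'$ as in (C4) for $\xi'' \ll \xi$. The function $\tau \mapsto d_\tau(\et) - \tau(a)$ is lower semicontinuous and strictly positive, so it is at least $3\te$ for some $\te > 0$. Take $\zt_0, \ldots, \zt_k$ from Lemma~\ref{L_Split}, and choose $\zt_j' \ll \zt_j$ with $\xi' \leq \sum_j \zt_j'$.

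Starting with $\et_0 = \et$, we construct $\et_1, \ldots, \et_{k+1}$ with
\[
\zt_j' + \et_{j+1} \leq \et_j \leq \zt_j + \et_{j+1}.
\]
Given $\et_j$, we have $\et \leq \sum_{i<j} \zt_i + \et_j$, so $d_\tau(\et_j) \geq 2\te$ for all $\tau \in \T(B)$. Proposition~\ref{P_Unif} gives $\zt_j \leq \et_j$, and (C3) gives $\et_{j+1}$. We conclude that $\xi' \leq \sum_j \zt_j' \leq \et$. This proves strict comparison.

If $(k+1)\xi \leq k\et$ and $0 \neq \xi' \ll \xi$, then $0 < d_\tau(\xi') < \infty$, so $d_\tau(\xi') < d_\tau(\et)$ for all~$\tau$. Hence $\Cu(B)$ is almost unperforated.

Almost divisibility now follows from \cite{Thi}, but can also be seen directly. Let $0 \neq \xi' \ll \xi$ and $k \in \N$, and take $a$ as in (C4). Then $\inf_\tau \tau(a) > 0$. Proposition~\ref{P_Sample} gives a positive element $e$ with $d_\tau(e)$ uniformly as close as we wish to $\tau(a)/(k + \frac12)$. So we can arrange that $k d_\tau(e) < \tau(a) < (k+1) d_\tau(e)$ for all~$\tau$. Strict comparison gives $k\cc{e} \leq \xi$ and $\xi' \leq (k+1)\cc{e}$.
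\end{proof}

\begin{cor}\label{C_SR}
In case (\ref{M2}) of Theorem~\ref{T_Main}, $B$ has stable rank one. If in addition $A$ is exact, then $B$ has real rank zero exactly when the image of $K_0(B)$ is dense in the continuous affine functions on $\T(B)$.
\end{cor}

\begin{proof}
Simple unital stably finite pure C*-algebras have stable rank one, by Corollary~1.3 of \cite{Lin}. If $A$ is exact then so is~$B$, and the second statement is Proposition~7.1 of \cite{Ror}.
\end{proof}

\begin{cor}\label{C_Outer}
Let $A$ be a simple unital exact pure C*-algebra, and let $\af$ be a pointwise outer action of an exact discrete group $G$ on~$A$. Then $\Cr(G,A,\af)$ is pure.
\end{cor}

\begin{proof}
The crossed product is simple by \cite{Kis}, and $\QT(A) = \T(A)$ by \cite{Haa}.
\end{proof}

\section{Pureness of Crossed Products by Actions on $C(X,D)$}\label{S_CXD}

In this section $X$ is a compact metric space, $D$ is a simple unital pure C*-algebra, and $A = C(X,D)$. This algebra is pure by Corollary~5.9 and Theorem~5.11 of \cite{SV}. An action $\af$ on $A$ \emph{lies over} an action on $X$ if $\af_g(f)(x) = f(g^{-1}x)$ for $f \in C(X)$. If the action on $X$ is minimal and topologically free, then $B$ is simple \cite{AS}.

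\begin{lem}\label{L_QT}
If $\QT(D) = \T(D)$, then $\QT(A) = \T(A)$.
\end{lem}

\begin{proof}
By the Krein--Milman theorem, we need only consider an extreme $\tau \in \QT(A)$. For $f \in C(X)$ with $0 \leq f \leq 1$, the maps $\tau(f \,\cdot\,)$ and $\tau((1-f) \,\cdot\,)$ are $2$-quasitraces with sum~$\tau$. So $\tau(fa) = \tau(f)\tau(a)$ for $a \in A$. Thus $\tau|_{C(X)}$ is evaluation at a point~$x$, and $\tau(a) = \tau(fa)$ whenever $f(x) = 1$. Norm continuity gives $\tau(a) = \tau(1 \otimes a(x))$, which is linear in~$a$.
\end{proof}

Without an assumption on quasitraces, we use towers, following \cite{Niu1} and \cite{ELNW}.

\begin{dfn}[\cite{Niu1}]
An action of a countable amenable group $G$ on $X$ has the \emph{uniform Rokhlin property} if, for every finite $K \subseteq G$ and $\ep > 0$, there are open sets $V_1, \ldots, V_S \subseteq X$ and finite sets $F_1, \ldots, F_S \subseteq G$ such that:
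\begin{enumerate}
\item The set $F_s^\circ = \{g \in F_s \colon Kg \subseteq F_s\}$ has at least $(1-\ep)|F_s|$ elements.
\item The sets $gV_s$, for $1 \leq s \leq S$ and $g \in F_s$, are disjoint, and their union has measure greater than $1 - \ep$ for every invariant probability measure.
\end{enumerate}
\end{dfn}

Every free minimal action of $\Z^d$ has this property \cite{Niu2}.

\begin{lem}\label{L_Folner}
Let $G$ be amenable. If $\xi, \et \in \Cu(A)$ and $\io(\xi) \leq \io(\et)$, then $\ld(\xi) \leq \ld(\et)$ for all $\ld \in \Lambda$.
\end{lem}

\begin{proof}
Passing to compactly contained elements and to matrices, we may assume $\xi = \cc{a}$ and $\et = \cc{b}$ with $a, b \in A_+$. Let $\ep > 0$. Choose $v \in B_0$, supported on a finite set~$K$, with $\|a - v^* b v\| < \ep$. Represent $B$ on the Hilbert module $\ell^2(G, A)$, and compress to a finite set $F \subseteq G$. Since $v$ maps $\ell^2(F, A)$ into $\ell^2(KF, A)$, we get
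\[
\bigoplus_{g \in F} \af_g^{-1}((a - \ep)_+) \precsim \bigoplus_{g \in KF} \af_g^{-1}(b)
\]
over~$A$. So $|F|\, \ld(\cc{(a-\ep)_+}) \leq |KF|\, \ld(\cc{b})$. Let $F$ run through F{\o}lner sets, and let $\ep \to 0$.
\end{proof}

\begin{lem}\label{L_Tower}
Assume that $\af$ lies over an action with the uniform Rokhlin property. Let $\xi' \ll \xi$ in $\Cu(B)$, and let $\te > 0$. Then there are $\om, \zt \in \Cub(A)$ with $\io(\om) \leq \xi$, $\xi' \leq \io(\om + \zt)$, and $\ld(\zt) < \te$ for all $\ld \in \Lambda$.
\end{lem}

\begin{proof}
Passing to matrices over~$D$, we may assume that there are $b \in B_+$ and $\ep > 0$ with $\cc{b} \leq \xi$ and $\xi' \leq \cc{(b - 2\ep)_+}$. Choose a positive $b_0 \in B_0$, supported on a finite set~$K$, with $\|b - b_0\| < \ep$. Choose towers for $K$ such that $O = \bigcup_s F_s^\circ V_s$ has measure greater than $1 - \te$ for all invariant probability measures. By compactness of the set of these measures, there is a continuous $f \colon X \to [0,1]$, compactly supported in~$O$, such that $\{x \colon f(x) < 1\}$ has measure less than $\te$ for all of them. Set $\zt = \cc{1 - f^2}$. Then $\ld(\zt) < \te$ for $\ld \in \Lambda$.

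Since the levels are disjoint, $(m_{g,h}) \mapsto \sum_{g,h} u_g m_{g,h} u_h^*$ defines a homomorphism $\bigoplus_s M_{F_s}(C_0(V_s, D)) \to B$. Every positive element of the domain is Cuntz equivalent over $B$ to its image. The range contains $f b_0 f$, because $K F_s^\circ \subseteq F_s$. Hence $\cc{(f b_0 f - \ep)_+} = \io(\om)$ for some $\om \in \Cub(A)$. We have $(f b_0 f - \ep)_+ \precsim f b f \precsim b$. Applying (C1) and (C2) to $b_0 = b_0^{1/2} f^2 b_0^{1/2} + b_0^{1/2}(1 - f^2) b_0^{1/2}$ gives $\xi' \leq \cc{(b_0 - \ep)_+} \leq \io(\om + \zt)$.
\end{proof}

\begin{thm}\label{T_CXD}
Let $X$ be a compact metric space, let $D$ be a simple unital pure C*-algebra, and let $\af$ be an action of a discrete group $G$ on $C(X,D)$ which lies over a minimal action on~$X$. Assume one of the following:
\begin{enumerate}
\item\label{X1} $G$ is exact, the action on $X$ is topologically free, and $\QT(D) = \T(D)$.
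\item\label{X2} $G$ is countable and amenable, and the action on $X$ is free and has the uniform Rokhlin property.
\end{enumerate}
Then $\Cr(G, C(X,D), \af)$ is simple and pure.
\end{thm}

\begin{proof}
Simplicity was noted above. Case (\ref{X1}) follows from Lemma~\ref{L_QT} and Theorem~\ref{T_Main}.

In case (\ref{X2}), by Corollary~\ref{C_PI} we may assume $\Lambda \neq \varnothing$. Let $0 \neq \xi' \ll \xi'' \ll \xi$ in $\Cu(B)$, and let $k \in \N$. By Lemma~\ref{L_Slice}, there is a nonzero $\om_0 \in \Cub(A)$ with $\io(\om_0) \leq \xi'$. A finite sum of translates of $\om_0$ dominates~$\cc{1}$, so $\te_0 = \inf_{\ld \in \Lambda} \ld(\om_0)$ is strictly positive. Set $\te = \te_0/(2k+3)$. Apply Lemma~\ref{L_Tower} to $\xi' \ll \xi''$, getting $\om$ and~$\zt$. By Lemma~\ref{L_Folner}, $\ld(\om) \geq (2k+2)\te$ for all $\ld \in \Lambda$.

For almost divisibility, choose $\nu$ with $2k\nu \leq \om \leq (2k+1)\nu$. Then $\ld(\zt) < \te < \ld(\nu)$ for $\ld \in \Lambda$, so $\io(\zt) \leq \io(\nu)$ by Proposition~\ref{P_Coeff}. Thus $k\io(2\nu) \leq \xi$ and $\xi' \leq (k+1)\io(2\nu)$.

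For almost unperforation, suppose $(k+1)\xi \leq k\et$. Choose $\et' \ll \et$ with $(k+1)\xi'' \leq k\et'$, and apply Lemma~\ref{L_Tower} to $\et' \ll \et$, getting $\om_1$ and~$\zt_1$. By Lemma~\ref{L_Folner}, $(k+1)\ld(\om) \leq k\ld(\om_1) + k\te$ for $\ld \in \Lambda$. So
\[
\ld(\om_1) \geq \ld(\om) + \ld(\om)/k - \te > \ld(\om) + \te > \ld(\om + \zt).
\]
Proposition~\ref{P_Coeff} gives $\xi' \leq \io(\om + \zt) \leq \io(\om_1) \leq \et$. Hence $\xi \leq \et$.
\end{proof}

\section{Examples}\label{S_Ex}

We illustrate the results with $D = \Cr(F_n)$, for $n \in \{2, 3, \ldots, \infty\}$. This algebra is simple, exact, and pure, and it has a unique tracial state. For $z \in (S^1)^n$, let $\ph_z \in \Aut(D)$ multiply the $k$-th standard generator by~$z_k$.

\begin{exa}
Let $G$ be any countable amenable group, acting minimally and topologically freely on a compact metric space~$X$. Let $z \colon G \times X \to (S^1)^n$ be a continuous cocycle, and set $\af_g(a)(gx) = \ph_{z(g,x)}(a(x))$. By Theorem~\ref{T_CXD} and Corollary~\ref{C_SR}, $C^*(G, C(X,D), \af)$ is pure and has stable rank one. We need no information about towers, mean dimension, or the simplex of invariant measures.
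\end{exa}

\begin{exa}
Let $h_1$ and $h_2$ be homeomorphisms of a compact metric space~$X$, with $h_1$ minimal. Let $\af_1$ and $\af_2$ be any automorphisms of $C(X,D)$ lying over them. These define an action $\af$ of $F_2$ with no nontrivial invariant ideals. Since $F_2$ is C*-simple, $\Cr(F_2, C(X,D), \af)$ is simple by Theorem~1.8 of \cite{BKKO}. By Theorem~\ref{T_Main} it is pure, whether or not the action on $X$ is topologically free. It has stable rank one if $h_1$ and $h_2$ have a common invariant probability measure, and it is purely infinite otherwise. The same argument gives pureness for any action of an exact C*-simple group on a unital exact pure C*-algebra with no nontrivial invariant ideals.
\end{exa}

\begin{exa}
By Corollary~\ref{C_Outer}, every pointwise outer action of an exact group on a simple unital exact pure C*-algebra has a pure reduced crossed product. The action may be inner in tracial representations, and may move the traces arbitrarily. For finite groups acting on such algebras, this shows that outerness can replace the Rokhlin type hypotheses in Sections 5 and~6 of \cite{ABMPS}.
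\end{exa}

\end{document}
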